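\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pw}[1]{^{\langle #1\rangle}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title{The distortion of locally Euclidean metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lift-and-project relaxations produce metric spaces whose small subsets embed isometrically into a normed space, while rounding them calls for an embedding of the whole space. Arora, Lov\'asz, Newman, Rabani, Rabinovich and Vempala asked how much distortion is needed to pass from the $k$-point subsets to all $n$ points. Charikar, Makarychev and Makarychev proved the upper bound $O(\log (n/k))$. For $k\le n^{0.99}$ this is no better than Bourgain's bound for arbitrary metric spaces.

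In this paper we settle the question for Hilbert space whenever $k\ge\log^3 n$: the worst-case distortion is $\Theta(\sqrt{\log n/\log k})$. For example, if every $\sqrt n$ points are Euclidean and $n$ is large, then the whole space embeds with distortion $1.3$. For $k=n^{1-o(1)}$ the distortion is $1+o(1)$. For $\ell_1$ and $k=n^{\alpha}$ we improve the upper bound from $O(\log n)$ to $O_\alpha(\sqrt{\log n})$, so linear programs of subexponential size approximate Sparsest Cut with general demands within this factor. The proof takes the randomized sparsification of test vectors, which Blekherman, Dey, Molinaro and Sun used to study matrices with positive semidefinite principal submatrices, and applies it to the rows of a signed heat kernel.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

A finite metric space $(X,\rho)$ embeds into $\ell_q$ with \emph{distortion} $D$ if there is a map $f:X\to\ell_q$ such that
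\[
\rho(x,y)\le\|f(x)-f(y)\|_q\le D\,\rho(x,y)\qquad\forall x,y\in X.
\]
The least such $D$ is denoted by $c_q(X)$. Every $n$-point space satisfies $c_1(X)\le c_2(X)=O(\log n)$~\cite{Bou}, and expanders attain this bound~\cite{LLR,AR}.

Embeddability can sometimes be decided on small subsets. By a theorem of Menger~\cite{Men}, a metric space embeds isometrically into Euclidean $\R^m$ as soon as every $m+3$ of its points do. No exact statement of this kind holds when the dimension is unrestricted, but one may hope for an approximate one. Arora et al.~\cite{ALNRRV} began the systematic study of such local-to-global statements. Their motivation came from optimization: a solution to the Sherali--Adams relaxation~\cite{SA} of a cut problem yields a metric whose small subsets embed isometrically into $\ell_1$, and whose square root therefore has Euclidean small subsets.

The strongest general results we know of are due to Charikar, Makarychev and Makarychev~\cite{CMM}. They showed that if all $k$-point subsets embed into $\ell_q$ with distortion $D$, then $c_q(X)=O(D\log(2n/k))$. For $\ell_1$ they proved that this is tight when $D$ is bounded away from $1$, and they gave the lower bound $\Omega(\log(n/k)/\log(1/\e))$ when $D=1+\e$. In the isometric case $D=1$, which is the one that arises from relaxations, their lower bound is
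\[
\Omega\left(\frac{\log n}{\log k+\log\log n}\right).
\]
Their construction gives the square root of this quantity for $\ell_2$. Thus for $k=\sqrt n$, in both $\ell_1$ and $\ell_2$, the answer could be anywhere between a constant and $\log n$. This leaves the following question.

\begin{quote}
\emph{If every $k$ points of an $n$-point metric space are exactly Euclidean, how far from Euclidean can the whole space be?}
\end{quote}

Our starting point is the work of Blekherman, Dey, Molinaro and Sun~\cite{BDMS} on symmetric matrices whose $k\times k$ principal submatrices are all positive semidefinite (PSD). To bound the Frobenius distance from such a matrix to the PSD cone, they replace an eigenvector by a random sparse vector with the same mean. The quadratic form is non-negative on sparse vectors, so on the eigenvector it can be negative by at most a variance term. Being Euclidean is also a PSD condition, and the same idea applies to it. However, an embedding must control every distance multiplicatively, at all scales at once, and for this we need test vectors other than eigenvectors.

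\subsection{Problem setup}

Our arguments tolerate a small local error, so we include one in the definition.

\begin{definition}[Locally Euclidean space]
Let $k\ge3$ be an integer and let $\e\ge0$. A metric space $X$ is \emph{$(k,\e)$-locally Euclidean} if $c_2(S)\le1+\e$ for every $S\subseteq X$ with $|S|\le k$. We write
\[
K:=\min\{k,1/\e\},
\]
with $K=k$ when $\e=0$.
\end{definition}

The question above asks for the order of
\[
\cD(n,k):=\sup\big\{c_2(X)\ :\ |X|\le n,\ X\text{ is $(k,0)$-locally Euclidean}\big\}.
\]
Any three points of a metric space are Euclidean, so $\cD(n,3)=\Theta(\log n)$. At the other end, $\cD(n,n)=1$.

We state the results in Section~\ref{sec:res} and discuss what remains open in Section~\ref{sec:con}. Section~\ref{sec:pre} collects notation and the known theorems that we use. The proofs occupy Sections~\ref{sec:core}--\ref{sec:l1}.

\section{Our results}\label{sec:res}

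We obtain:
\begin{itemize}
\item Upper bounds on $\cD(n,k)$ that match the known lower bound for all $k\ge\log^3n$.
\item An improved upper bound for spaces that embed locally into $\ell_1$, and with it new guarantees for linear relaxations of Sparsest Cut.
\end{itemize}

\subsection{Upper bounds}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If $X$ is a $(k,\e)$-locally Euclidean space with $n\ge k$ points and $K\ge\log^3n$, then
\[
c_2(X)\le C\sqrt{\frac{\log n}{\log K}}.
\]
In particular, $\cD(n,k)=O(\sqrt{\log n/\log k})$ for $\log^3n\le k\le n$.
\end{theorem}

So the distortion is bounded when $K$ is a power of $n$. In that regime we get an explicit constant, which tends to $1$ as the exponent does.

\begin{theorem}\label{thm:poly}
Fix $\alpha\in(0,1)$. If $X$ is a $(k,\e)$-locally Euclidean space with $n\ge k$ points and $K\ge n^\alpha$, then
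\[
c_2(X)\le\sqrt{\frac{1+(1-\alpha)^2}{1-(1-\alpha)^2}}+o(1),
\]
where the last term depends only on $\alpha$ and $n$, and tends to $0$ as $n\to\infty$.
\end{theorem}

For $\alpha=1/2$ the constant is $\sqrt{5/3}<1.3$. Letting $\alpha\to1$ shows that $\cD(n,k)=1+o(1)$ whenever $k=n^{1-o(1)}$.

Both theorems come from one argument. By duality, an obstruction to embedding $X$ is a Laplacian whose edge weights have both signs. We run the heat flow $P_t$ of this Laplacian and follow its signed mean squared displacement $\cE(t)$. Sparsifying the rows of $P_t$ gives
\begin{equation}\label{eq:idea}
\cE(2t)\le2\cE(t)+\text{error},
\end{equation}
where the error is $O(1/K)$ times a product of absolute moments of the rows. The obstruction makes $\cE'(0)$ negative. If the error is small, \eqref{eq:idea} then pushes $\cE(t)$ below the lowest value that the diameter of $X$ permits. The difficulty is that $P_t$ has entries of both signs, so its absolute moments may be very large. We show that an obstruction to distortion of order $\sqrt p$ makes $P_t$ bounded on weighted $\ell_p$ spaces. The product of the moments then loses only a factor of order $n^{2/p}$, which $K$ absorbs once $p$ is of order $\log n/\log K$. The details are in Sections~\ref{sec:core} and~\ref{sec:scales}.

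Several ingredients besides the sparsification of~\cite{BDMS} come from earlier work. We sample coordinates as in Maurey's empirical method~\cite{Pis}. For Markov chains in Hilbert space, \eqref{eq:idea} holds with no error, and is an instance of Ball's Markov type inequality~\cite{Ball}. O'Donnell and Schramm~\cite{OS}, and then Hopkins, Schramm and Trevisan~\cite{HST}, used local PSD constraints to propagate correlations along random walks. Kothari and Lin~\cite{KL} derive an approximate Cauchy--Schwarz inequality from such constraints. Our heat kernel estimate adapts the Stroock--Varopoulos inequality~\cite{Str,Var} and Davies's method of weights~\cite{Dav} to Laplacians with weights of both signs.

\subsection{Lower bound}

Theorem~\ref{thm:main} cannot be improved for $\e=0$.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that $\cD(n,k)\ge c\sqrt{\log n/\log k}$ whenever $\max\{3,\log n\}\le k\le n$. Consequently,
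\[
\cD(n,k)=\Theta\left(\sqrt{\frac{\log n}{\log k}}\right)\qquad\text{for }\log^3n\le k\le n.
\]
\end{theorem}

The lower bound is essentially that of~\cite{CMM}, and we do not claim it as new. It uses exponentially decaying correlations on an expander of high girth. We give a short proof of the Euclidean version in Section~\ref{sec:lower}, so that both sides of the estimate can be checked here.

\subsection{Locally $\ell_1$ spaces and Sparsest Cut}

Chang, Naor and Ren~\cite{CNR}, refining the rounding of Arora, Rao and Vazirani~\cite{ARV}, bound the distortion of a space in terms of a much weaker kind of global embedding. Theorem~\ref{thm:main} supplies such an embedding from local information alone.

\begin{theorem}\label{thm:l1}
For every $\alpha\in(0,1)$ there is a constant $C_\alpha$ with the following property. Let $X$ be an $n$-point metric space in which every subset of at most $\lceil n^\alpha\rceil$ points embeds into $\ell_1$ with distortion at most $1+n^{-\alpha}$. Then
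\[
c_1(X)\le c_2(X)\le C_\alpha\sqrt{\log n}.
\]
\end{theorem}

The bound on $c_2(X)$ is attained by the Hamming cube~\cite{Enf}. If the local distortion is relaxed to any constant greater than $1$, then $c_1(X)$ can be of order $\log n$~\cite{CMM}. So the isometric problem has a different answer from the problem with constant local distortion.

An instance of Sparsest Cut consists of capacities $g_{ij}\ge0$ and demands $h_{ij}\ge0$ on the pairs of $[n]$, where not all demands are zero. Its value $\OPT$ is the minimum of
\begin{equation}\label{eq:ratio}
\frac{\sum_{i<j}g_{ij}\,\rho(i,j)}{\sum_{i<j}h_{ij}\,\rho(i,j)}
\end{equation}
over the cut semimetrics $\rho$ for which the denominator is positive. Let $\LP_k$ be the minimum of \eqref{eq:ratio} over those $\rho$ whose restriction to each $k$-set is a non-negative combination of cut semimetrics. This is a linear program of size $n^{O(k)}$, and its constraints are implied by the Sherali--Adams relaxation of degree $k$. Let $\lambda$ be the minimum of \eqref{eq:ratio} over $\rho(i,j)=(x_i-x_j)^2$ with $x\in\R^n$. Both $\LP_k$ and $\lambda$ are lower bounds on $\OPT$.

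\begin{theorem}\label{thm:cut}
The following hold for every instance of Sparsest Cut and $3\le k\le n$.
\begin{enumerate}
\item If $k\ge n^\alpha$, then $\OPT\le C_\alpha\sqrt{\log n}\cdot\LP_k$.
\item If $k\ge\log^3n$, then $\LP_k\ge c\,\dfrac{\log k}{\log n}\,\lambda$ for an absolute constant $c>0$.
\end{enumerate}
\end{theorem}

For fixed $\alpha$, the first item improves the factor $O(\log n)$ that follows from~\cite{LLR,AR,CMM}. It matches the order of the integrality gap of the Goemans--Linial semidefinite program (see~\cite{CNR}). When $h_{ij}$ is the product of the $g$-degrees of $i$ and $j$ divided by the total degree, $\lambda$ is the second smallest eigenvalue of the normalized Laplacian. The second item therefore answers the third open problem of~\cite{HST}, which asks whether subexponential linear programs can certify expansion about as well as this eigenvalue does. Theorems~\ref{thm:l1} and~\ref{thm:cut} are proved in Section~\ref{sec:l1}.

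\section{Conclusion and open questions}\label{sec:con}

Table~\ref{tab} summarizes the bounds for spaces whose $k$-point subsets embed isometrically.

\begin{table}[h]
\centering
\caption{Worst-case distortion of the whole space}\label{tab}
\smallskip
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
Target and regime & Upper bound in \cite{CMM} & New upper bound & Lower bound\\
\hline
$\ell_2$, $\ k\ge\log^3n$ & $O(\log(2n/k))$ & $O(\sqrt{\log n/\log k})$ & $\Omega(\sqrt{\log n/\log k})$\\
\hline
$\ell_2$, $\ k=n^{1-o(1)}$ & $O(\log(2n/k))$ & $1+o(1)$ & $1$\\
\hline
$\ell_1$, $\ k=n^\alpha$ & $O(\log n)$ & $O_\alpha(\sqrt{\log n})$ & $\Omega(1/\alpha)$\\
\hline
\end{tabular}
\end{table}

Three questions remain. First, we do not determine $\cD(n,k)$ for $k<\log^3n$. The case $k=3$ shows that Theorem~\ref{thm:main} needs some lower bound on $k$. Second, Theorem~\ref{thm:poly} gives distortion $1+O(\delta^2)$ for $k=n^{1-\delta}$ with $\delta$ small and fixed, and we have no matching lower bound. Third, for $\ell_1$ we narrow the gap but do not close it. An upper bound depending only on $\alpha$ would give a constant-factor approximation of the value of Sparsest Cut in subexponential time.

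\section{Notation and Preliminaries}\label{sec:pre}

Logarithms are natural unless a base is shown, and $\|\cdot\|$ is the Euclidean norm. We identify an $n$-point space with $[n]=\{1,\dots,n\}$, and we write $d$ for the matrix of squared distances $d_{ij}=\rho(i,j)^2$. The \emph{aspect ratio} of the space is its largest distance divided by its smallest non-zero distance. The standard basis of $\R^n$ is $e_1,\dots,e_n$. A vector is \emph{$k$-sparse} if at most $k$ of its entries are non-zero.

A \emph{weighting} $g$ assigns a number $g_{ij}=g_{ji}\ge0$ to each pair $i\neq j$. We set
\[
Q_g(x):=\sum_{i<j}g_{ij}(x_i-x_j)^2,\qquad g\cdot d:=\sum_{i<j}g_{ij}d_{ij}.
\]
An inequality such as $Q_g\ge Q_h$ means that it holds at every $x\in\R^n$.

\subsection{Embeddings}

We use three classical facts (see~\cite{Sch,DL}). Finite subsets of $\ell_2$ embed isometrically into $\ell_1$. The square root of an $\ell_1$ metric is Euclidean. Finally, if $(d_{ij})$ are squared Euclidean distances and $R>0$, then so are $(1-e^{-d_{ij}/R^2})$; this is Schoenberg's theorem.

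We also need the dual description of Euclidean distortion.

\begin{lemma}[\cite{LLR}]\label{lem:dual}
Let $D\ge1$. If $h\cdot d\le D^2\,g\cdot d$ for all weightings $g,h$ with $Q_g\ge Q_h$, then $c_2(X)\le D$.
\end{lemma}

\begin{proof}
If $c_2(X)>D$, then the box $\prod_{i<j}[d_{ij}/D^2,d_{ij}]$ is disjoint from the closed convex cone of squared Euclidean distances. So some linear functional is non-negative on the cone and negative on the box. Let $g$ and $h$ be the positive and negative parts of its coefficient vector. Then $Q_g\ge Q_h$, while the maximum of the functional on the box is $g\cdot d-h\cdot d/D^2<0$.
\end{proof}

The next theorem is used only for Theorem~\ref{thm:l1} and the first item of Theorem~\ref{thm:cut}.

\begin{theorem}[Chang, Naor and Ren~\cite{CNR}]\label{thm:CNR}
For every $s\in(0,1)$ there is a constant $C(s)$ with the following property. Suppose that an $n$-point metric space $(X,\rho)$ has an injective map $f$ into Hilbert space such that, for all $x,y,z\in X$,
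\[
\rho(x,y)\le s\,\rho(x,z)\quad\Longrightarrow\quad\|f(x)-f(y)\|\le\tfrac12\|f(x)-f(z)\|.
\]
Then $c_2(X)\le C(s)\sqrt{\log n}$.
\end{theorem}

\subsection{Two-point inequalities}

For $x\in\R$ and $s>0$ let $x\pw{s}:=\sgn(x)|x|^s$. The lower bound contained in \eqref{eq:SV} below is the Stroock--Varopoulos inequality.

\begin{lemma}\label{lem:two}
Let $p\ge2$ and $\delta:=1-2/p$. For $x,y\in\R$ put $\Delta:=x\pw{p/2}-y\pw{p/2}$ and $M:=\max\{|x|,|y|\}$. Then
\begin{align}
\big|(x-y)(x\pw{p-1}-y\pw{p-1})-\Delta^2\big|&\le\delta^2\Delta^2,\label{eq:SV}\\
\big|y\,x\pw{p-1}-x\,y\pw{p-1}\big|&\le2M^{p/2}|\Delta|.\label{eq:anti}
\end{align}
\end{lemma}

\begin{proof}
Both left-hand sides vanish if $xy=0$. Otherwise let $\sigma:=\sgn(xy)$ and $B:=2|xy|^{p/2}$, and define $\tau$ by $e^\tau=|x/y|^{p/2}$. Expanding the products gives
\[
(x-y)(x\pw{p-1}-y\pw{p-1})=B(\cosh\tau-\sigma\cosh\delta\tau),\qquad\Delta^2=B(\cosh\tau-\sigma).
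\]
Comparing power series shows that $0\le\cosh\delta\tau-1\le\delta^2(\cosh\tau-1)$, which proves \eqref{eq:SV}. The left-hand side of \eqref{eq:anti} equals
\[
B|\sinh\delta\tau|\le B|\sinh\tau|=\big||x|^p-|y|^p\big|\le2M^{p/2}|\Delta|.\qedhere
\]
\end{proof}

\section{Spaces of bounded aspect ratio: Sparsifying a signed heat kernel}\label{sec:core}

The following proposition is the main step. It has a logarithmic dependence on the aspect ratio, which we remove in Section~\ref{sec:scales}.

\begin{proposition}\label{prop:core}
There is an absolute constant $C_0$ with the following property. Let $X$ be a $(k,\e)$-locally Euclidean space with $n\ge k$ points, $K\ge4$, and aspect ratio at most $\Phi$. Let $p\ge2$ and $\gamma>0$, and suppose that
\[
\beta:=\Big(1-\frac2p\Big)^2+\gamma<1\qquad\text{and}\qquad\eta:=\frac{C_0\,n^{2/p}\log(n\Phi)}{\gamma K}<1.
\]
Then
\[
c_2(X)^2\le\frac{1+\beta}{1-\beta}\cdot\frac{1+\eta}{1-\eta}.
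\]
\end{proposition}

By Lemma~\ref{lem:dual}, after rescaling $g$, it is enough to consider weightings with
\begin{equation}\label{eq:hyp}
(1-\beta)Q_g\ge(1+\beta)Q_h
\end{equation}
and to show that
\begin{equation}\label{eq:goal}
h\cdot d-g\cdot d\le\eta\,(g\cdot d+h\cdot d).
\end{equation}
Fix such $g$ and $h$ for the rest of the section. Increasing $g$ preserves \eqref{eq:hyp}, so by continuity we may assume that every $g_{ij}$ is positive. Scale the metric so that its non-zero distances lie in $[1,\Phi]$. Define
\[
w_i:=\sum_{j\ne i}(g_{ij}+h_{ij})\,d_{ij}>0,
\]
and scale $g$ and $h$ by a common factor so that
\begin{equation}\label{eq:norm}
\sum_iw_i=2(g\cdot d+h\cdot d)=1.
\end{equation}

\subsection{Randomized sparsification}

In a Euclidean space, $y^\top d\,y\le0$ for every vector $y$ whose entries sum to zero. In $X$ this holds approximately for sparse $y$. Sampling extends it to dense vectors, with an error that is small when the vector is concentrated near one point.

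\begin{lemma}\label{lem:sparse}
Let $i\in[n]$, and let $r\in\R^n$ satisfy $\sum_jr_j=1$. Put $a:=\sum_j|r_j|$ and $b:=\sum_j|r_j|d_{ij}$. Then
\[
\sum_{j,l}r_jr_l\,d_{jl}\le2\sum_jr_j\,d_{ij}+\frac{40\,ab}{K}.
\]
\end{lemma}

\begin{proof}
First let $y$ be a $k$-sparse vector whose entries sum to zero. Since $(1+\e)^2\le1+3\e$, there are Euclidean points $z_j$, indexed by the support of $y$, with $d_{jl}\le\|z_j-z_l\|^2\le(1+3\e)d_{jl}$. They satisfy
\[
\sum_{j,l}y_jy_l\|z_j-z_l\|^2=-2\Big\|\sum_jy_jz_j\Big\|^2\le0.
\]
Together with $d_{jl}\le2d_{ij}+2d_{il}$, this gives
\begin{equation}\label{eq:local}
y^\top d\,y\le3\e\sum_{j,l}|y_j||y_l|\,d_{jl}\le12\e\,\|y\|_1\sum_j|y_j|\,d_{ij}.
\end{equation}

Now let $m:=k-1$. Draw $J_1,\dots,J_m$ independently with $\Pr(J_s=j)=|r_j|/a$, and set
\[
\xi_s:=a\,\sgn(r_{J_s})\,(e_{J_s}-e_i),\qquad Y:=\frac1m\sum_{s=1}^m\xi_s.
\]
The vector $Y$ is $k$-sparse and its entries sum to zero. Moreover, $\|Y\|_1\le2a$ and $\E\sum_j|Y_j|d_{ij}\le b$. So \eqref{eq:local} gives $\E[Y^\top d\,Y]\le24\e ab$.

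We can also compute this expectation exactly. Let $u:=r-e_i$. Then $\E\xi_s=u$ and $\E[\xi_s^\top d\,\xi_s]=-2a^2\,\E d_{iJ_s}=-2ab$. By independence,
\[
\E[Y^\top d\,Y]=\frac{m-1}{m}\,u^\top d\,u-\frac{2ab}{m}.
\]
Since $k\ge4$, we conclude that
\[
u^\top d\,u\le\Big(\frac{24\e m}{m-1}+\frac2{m-1}\Big)ab\le\Big(36\e+\frac4k\Big)ab\le\frac{40\,ab}{K}.
\]
The lemma follows because $u^\top d\,u=\sum_{j,l}r_jr_ld_{jl}-2\sum_jr_jd_{ij}$.
\end{proof}

\subsection{The test vectors and their moments}

Define
\[
L:=\sum_{i<j}(g_{ij}-h_{ij})(e_i-e_j)(e_i-e_j)^\top,\qquad A:=\diag(w)^{-1}L,\qquad P_t:=e^{-tA}\quad(t\ge0).
\]
The matrix $L$ is symmetric and its rows sum to zero. Hence
\begin{equation}\label{eq:rev}
\sum_jP_t(i,j)=1\qquad\text{and}\qquad w_iP_t(i,j)=w_jP_t(j,i).
\end{equation}
We will apply Lemma~\ref{lem:sparse} to the rows of $P_t$, so we need to bound
\[
a_i(t):=\sum_j|P_t(i,j)|\qquad\text{and}\qquad b_i(t):=\sum_j|P_t(i,j)|\,d_{ij}.
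\]
This is the only place where \eqref{eq:hyp} is used.

\begin{lemma}\label{lem:heat}
Let $t>0$ and $T:=8t/\gamma$. For every $o\in[n]$,
\[
T\,a_o(t)+b_o(t)\le e\,T\,w_o^{-1/p}.
\]
In particular, $a_o(t)\le e\,w_o^{-1/p}$ and $a_o(t)\,b_o(t)\le2T\,w_o^{-2/p}$.
\end{lemma}

\begin{proof}
Define $\psi_j:=(\sqrt T+\rho(o,j))^2$ and $f_j:=\sgn(P_t(o,j))\,\psi_j$. For $0\le s\le t$ let
\[
v_j(s):=\frac{(P_sf)_j}{\psi_j},\qquad N(s):=\sum_jw_j|v_j(s)|^p.
\]
Then $N(0)\le1$. We will show that $N'(s)\le pN(s)/t$. Since $w_j\frac{d}{ds}(P_sf)_j=-(LP_sf)_j$, we have
\begin{equation}\label{eq:deriv}
\frac{N'}{p}=-\sum_{i<j}(g_{ij}-h_{ij})\,\Gamma_{ij},\qquad\text{where}\quad
\Gamma_{ij}:=(\psi_iv_i-\psi_jv_j)\bigg(\frac{v_i\pw{p-1}}{\psi_i}-\frac{v_j\pw{p-1}}{\psi_j}\bigg).
\end{equation}

Fix a pair $\{i,j\}$. As $\Gamma_{ij}$ is symmetric in $i$ and $j$, we may assume that $\kappa:=\sqrt{\psi_j/\psi_i}\ge1$. Let $\omega:=\rho(i,j)/\sqrt T$. The triangle inequality gives $\kappa\le1+\omega$, and therefore
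\[
0\le1-\kappa^{-2}\le\kappa-\kappa^{-1}\le2\omega.
\]
Write $x:=v_i$ and $y:=v_j$, and let $\delta,\Delta,M$ be as in Lemma~\ref{lem:two}. Then
\begin{align*}
\Gamma_{ij}&=|x|^p+|y|^p-\kappa^2\,y\,x\pw{p-1}-\kappa^{-2}\,x\,y\pw{p-1}\\
&=(x-y)(x\pw{p-1}-y\pw{p-1})-(1-\kappa^{-2})\big(y\,x\pw{p-1}-x\,y\pw{p-1}\big)-(\kappa-\kappa^{-1})^2\,y\,x\pw{p-1}.
\end{align*}
We apply Lemma~\ref{lem:two} to the first two terms, and then use the AM--GM inequality and $\gamma<1$:
\begin{align*}
|\Gamma_{ij}-\Delta^2|&\le\delta^2\Delta^2+4\omega M^{p/2}|\Delta|+4\omega^2M^p\\
&\le(\delta^2+\gamma)\Delta^2+\frac{8\omega^2}{\gamma}M^p\\
&\le\beta\Delta^2+\frac{d_{ij}}{t}\big(|v_i|^p+|v_j|^p\big).
\end{align*}

Let $z$ be the vector with entries $z_i:=v_i\pw{p/2}$, so that $\Delta=z_i-z_j$. Substituting the last estimate into \eqref{eq:deriv} gives
\[
\frac{N'}{p}\le-(1-\beta)Q_g(z)+(1+\beta)Q_h(z)+\frac1t\sum_{i<j}(g_{ij}+h_{ij})\,d_{ij}\big(|v_i|^p+|v_j|^p\big).
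\]
By \eqref{eq:hyp}, the first two terms have a non-positive sum. By the definition of $w$, the third term equals $N/t$. Hence $N'\le pN/t$, and so $N(t)\le e^p$. In particular, $|v_o(t)|\le e\,w_o^{-1/p}$.

Finally, $\psi_o=T$ and $\psi_j\ge T+d_{oj}$, so
\[
T\,a_o(t)+b_o(t)\le\sum_j|P_t(o,j)|\,\psi_j=T\,v_o(t)\le e\,T\,w_o^{-1/p}.
\]
The bound on the product follows from $4Ta_ob_o\le(Ta_o+b_o)^2$ and $e^2<8$.
\end{proof}

\subsection{Doubling the time}

Define
\[
\cE(t):=\sum_{i,j}w_iP_t(i,j)\,d_{ij}\qquad\text{and}\qquad\zeta:=\frac{320\,n^{2/p}}{\gamma K}.
\]

\begin{lemma}\label{lem:double}
For every $t>0$ we have $\dfrac{\cE(2t)}{2t}\le\dfrac{\cE(t)}{t}+\zeta$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sparse} to the point $i$ and the $i$th row of $P_t$, multiply by $w_i$, and sum over $i$. By \eqref{eq:rev},
\[
\sum_iw_iP_t(i,j)P_t(i,l)=w_jP_{2t}(j,l),
\]
so the left-hand sides add up to $\cE(2t)$. Using Lemma~\ref{lem:heat}, we get
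\[
\cE(2t)\le2\cE(t)+\frac{40}{K}\sum_iw_i\,a_i(t)\,b_i(t)\le2\cE(t)+\frac{640\,t}{\gamma K}\sum_iw_i^{1-2/p}.
\]
By concavity and \eqref{eq:norm}, the last sum is at most $n^{2/p}$. Now divide by $2t$.
\end{proof}

\subsection{Concluding the proof of Proposition~\ref{prop:core}}

We compare a very short time with a very long one. Let $\ell:=\lceil\log_2(4K\Phi^2)\rceil$, $t_0:=2^{-\ell}$ and $t_1:=2^\ell$.

Since $d_{ij}\ge1$ for $i\ne j$, each row of $A$ has $\ell_1$ norm at most $2$. So each row of $P_{t_0}-I+t_0A$ has $\ell_1$ norm at most $e^{2t_0}-1-2t_0\le4t_0^2$. We also have $d_{ii}=0$ and $-\sum_{i,j}w_iA_{ij}d_{ij}=2(g\cdot d-h\cdot d)$. It follows that
\[
\frac{\cE(t_0)}{t_0}\le2(g\cdot d-h\cdot d)+4t_0\Phi^2\le2(g\cdot d-h\cdot d)+\frac\zeta2.
\]
At the other end, Lemma~\ref{lem:heat} gives
\[
\frac{|\cE(t_1)|}{t_1}\le\frac{\Phi^2}{t_1}\sum_iw_i\,a_i(t_1)\le\frac{e\,\Phi^2n^{1/p}}{t_1}\le\frac\zeta2.
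\]
Applying Lemma~\ref{lem:double} a total of $2\ell$ times yields $\cE(t_1)/t_1\le\cE(t_0)/t_0+2\ell\zeta$. Hence
\[
2(h\cdot d-g\cdot d)\le(2\ell+1)\zeta.
\]
Since $4\le K\le n$, we have $\ell=O(\log(n\Phi))$. So the right-hand side is at most $\eta$ for a suitable absolute constant $C_0$. By \eqref{eq:norm} this is \eqref{eq:goal}, and the proposition is proved.\qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:poly}: Removing the aspect ratio}\label{sec:scales}

As is common in embedding arguments, we treat a limited range of scales at a time. We have to do so in a way that keeps the space locally Euclidean. For Theorem~\ref{thm:poly} we can also afford to lose only a factor $1+o(1)$.

\subsection{Restricting to a range of scales}

\begin{lemma}\label{lem:trunc}
Let $(X,\rho)$ be $(k,\e)$-locally Euclidean, and let $0<r\le R$. For $i\ne j$ define
\[
\rho'(i,j)^2:=R^2\big(1-e^{-d_{ij}/R^2}\big)+r^2.
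\]
Then $\rho'$ is a $(k,\e)$-locally Euclidean metric with aspect ratio at most $2R/r$.
\end{lemma}

\begin{proof}
Let $\varphi(s):=R^2(1-e^{-s/R^2})+r^2$. Applying $\varphi$ to the off-diagonal entries of a matrix of squared Euclidean distances gives another such matrix. This follows from Schoenberg's theorem, since the term $r^2$ is realized by a regular simplex in additional coordinates. Applied to triples, this shows that $\rho'$ is a metric.

The function $\varphi$ is increasing, concave and non-negative on $[0,\infty)$. So $s\le s'\le(1+\e)^2s$ implies $\varphi(s)\le\varphi(s')\le(1+\e)^2\varphi(s)$, and each $k$-point subset still embeds with distortion $1+\e$. Finally, $r^2\le\varphi\le2R^2$.
\end{proof}

The next lemma lets us discard the pairs that lie below the chosen range.

\begin{lemma}\label{lem:collapse}
Given Euclidean points $z_1,\dots,z_n$ and $r>0$, there are Euclidean points $z'_1,\dots,z'_n$ such that
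\[
\|z_i-z_j\|-n^2r\le\|z'_i-z'_j\|\le\|z_i-z_j\|\qquad\forall i,j,
\]
and $z_i'=z_j'$ whenever $\|z_i-z_j\|\le r$.
\end{lemma}

\begin{proof}
We may assume that the points lie in $\R^n$. In each coordinate, sort the $n$ values and shrink to zero every gap of length at most $r$ between consecutive values. Keep the other gaps as they are. The absolute difference of two points in one coordinate drops by an amount between $0$ and $nr$, which gives the two inequalities. If $\|z_i-z_j\|\le r$, then in every coordinate all the gaps between $z_i$ and $z_j$ are removed.
\end{proof}

\begin{proposition}\label{prop:scales}
Let $n\ge4$ and $m\ge3$ be integers, and let $1\le D\le n$. Suppose that every $(k,\e)$-locally Euclidean $n$-point space with aspect ratio at most $2n^{5m}$ has Euclidean distortion at most $D$. Then every $(k,\e)$-locally Euclidean $n$-point space $X$ satisfies
\[
c_2(X)\le\frac{n}{n-1}\sqrt{\frac{m+4}{m-2}}\;D.
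\]
\end{proposition}

\begin{proof}
Let $B:=n^5$. For $s\in\Z$, let $\rho_s$ be the metric given by Lemma~\ref{lem:trunc} with $r=B^s$ and $R=B^{s+m}$. By assumption there is a Euclidean embedding of $X$ whose distances lie between $\rho_s/D$ and $\rho_s$. Apply Lemma~\ref{lem:collapse} to its image with parameter $2B^s$. Call the resulting map $F_s$, and translate it so that $F_s(1)=0$.

Fix $i\ne j$. Write $\rho:=\rho(i,j)$ and $x_s:=\|F_s(i)-F_s(j)\|$, and let $u$ be the integer with $B^u\le\rho<B^{u+1}$. For every $s$,
\[
x_s^2\le\rho_s(i,j)^2\le\min\{\rho^2,B^{2(s+m)}\}+B^{2s}.
\]
If $s>u$, then $\rho_s(i,j)\le2B^s$, and so $x_s=0$. Therefore
\[
\sum_{s\in\Z}x_s^2\le m\rho^2+\sum_{s\le u-m}B^{2(s+m)}+\sum_{s\le u}B^{2s}\le(m+4)\rho^2.
\]

For the lower bound, consider the $m-2$ values of $s$ with $u+2-m\le s\le u-1$. For these we have $B^{s+m}\ge B\rho$ and $B^s\le\rho/B$. The inequality $1-e^{-y}\ge y(1-y)$ gives $\rho_s(i,j)\ge(1-1/B)\rho$. Using $D\le n$, we obtain
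\[
x_s\ge\Big(1-\frac1B\Big)\frac\rho D-\frac{2n^2\rho}{B}\ge\Big(1-\frac1{n^5}-\frac2{n^2}\Big)\frac\rho D\ge\Big(1-\frac1n\Big)\frac\rho D.
\]
The orthogonal sum $\bigoplus_sF_s$ is well defined by the upper bound, and the two bounds show that it has the stated distortion.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:main}}

By Bourgain's theorem~\cite{Bou}, we may assume that $n$ exceeds any given absolute constant. Set
\[
p:=\frac{8\log n}{\log K}\ge8,\qquad\gamma:=\frac1p,\qquad m:=3,\qquad\Phi:=2n^{15}.
\]
In Proposition~\ref{prop:core} we then have $\beta\le1-1/p$ and $n^{2/p}=K^{1/4}$. Since $K\ge\log^3n$,
\[
\eta=O\Big(\frac{p\log n}{K^{3/4}}\Big)=O\big((\log n)^{-1/4}\big),
\]
which is at most $1/2$ for large $n$. So every $(k,\e)$-locally Euclidean $n$-point space with aspect ratio at most $\Phi$ has distortion at most $\sqrt{6p}\le n$. Proposition~\ref{prop:scales} now gives $c_2(X)=O(\sqrt p)$.\qed

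\subsection{Concluding the proof of Theorem~\ref{thm:poly}}

Fix $\alpha'\in(0,\alpha)$, and set
\[
p:=\frac2{\alpha'},\qquad\gamma:=\frac1{\log n},\qquad m:=\lceil\log n\rceil,\qquad\Phi:=2n^{5m}.
\]
Then $\beta=(1-\alpha')^2+o(1)$ and $\eta=O(n^{\alpha'-\alpha}\log^3n)=o(1)$. Propositions~\ref{prop:core} and~\ref{prop:scales} give
\[
c_2(X)^2\le\frac{1+(1-\alpha')^2}{1-(1-\alpha')^2}+o(1),
\]
uniformly in $X$. Since $\alpha'$ can be taken arbitrarily close to $\alpha$, the theorem follows.\qed

\section{Proof of Theorem~\ref{thm:lower}: Expanders of high girth}\label{sec:lower}

As $\cD(n,k)\ge1$, we may assume that $n$ is large. By~\cite{LPS}, there is a $6$-regular graph $G$ with between $\Omega(n)$ and $n$ vertices, girth $\Omega(\log n)$, and second largest adjacency eigenvalue at most $2\sqrt5$. Let $R:=\lfloor c'\log n\rfloor$, where $c'\in(0,1)$ is a small absolute constant. We choose it so that the girth exceeds $2R$ and every ball of radius $R$ contains at most half of the vertices. Note that $R\le k$.

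Put $\tau:=k^{-9/R}$, and define
\[
M_{xy}:=\begin{cases}\tau^{\mathrm{dist}_G(x,y)}&\text{if }\mathrm{dist}_G(x,y)\le R,\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:girth}
Every principal submatrix of $M+\frac1RI$ of order at most $k$ is PSD.
\end{lemma}

\begin{proof}
Let $S$ be a set of at most $k$ vertices. Let $H$ be the subgraph formed by $S$ and the shortest paths between those pairs in $S$ that are at distance at most $R$. It has at most $k^2R\le k^3$ vertices. Let $A_s$ be the symmetric matrix that counts non-backtracking walks of length $s$ in $H$.

By the girth assumption, two distinct non-backtracking walks of length at most $R$ from the same vertex have different endpoints. Splitting longer walks into pieces, we see that the row sums of $A_s$ are at most $k^{3\lceil s/R\rceil}$. So the series $Z(\theta):=\sum_{s\ge0}\theta^sA_s$ converges uniformly on $[0,\tau]$, and the operator norm of $\sum_{s>R}\tau^sA_s$ is at most
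\begin{equation}\label{eq:tail}
R\sum_{j\ge1}k^{-9j}k^{3(j+1)}\le\frac{2R}{k^3}\le\frac1R.
\end{equation}

Let $\Lambda$ be the diagonal matrix of degrees in $H$. We have $A_2=A_1^2-\Lambda$, and $A_{s+1}=A_sA_1-A_{s-1}(\Lambda-I)$ for $s\ge2$. These recurrences give the standard identity (see~\cite{Bass})
\[
Z(\theta)\big(I-\theta A_1+\theta^2(\Lambda-I)\big)=(1-\theta^2)I.
\]
Thus $Z(\theta)$ is symmetric and invertible on all of $[0,\tau]$. Since $Z(0)=I$, continuity shows that $Z(\tau)$ is positive definite. On $S\times S$ the matrix $\sum_{s\le R}\tau^sA_s$ coincides with $M$, so the lemma follows from \eqref{eq:tail}.
\end{proof}

Define $\rho(x,y)^2:=2(1+\frac1R-M_{xy})$ for $x\ne y$. By Lemma~\ref{lem:girth}, these are squared Euclidean distances on every set of at most $k$ vertices. As $k\ge3$, it follows that $\rho$ is a $(k,0)$-locally Euclidean metric. On the edges of $G$ we have
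\[
\rho^2=2\Big(1-\tau+\frac1R\Big)\le\frac{20\log k}{R},
\]
whereas $\rho^2\ge2$ on at least half of all ordered pairs.

Let $f$ be a Euclidean embedding of distortion $D$. The normalized spectral gap of $G$ is at least $1-\sqrt5/3>1/4$. So the average of $\|f(x)-f(y)\|^2$ over the edges is at least a quarter of its average over all ordered pairs. This gives $20D^2\log k/R\ge1/4$, that is, $D^2=\Omega(\log n/\log k)$. The second statement of the theorem follows by combining this with Theorem~\ref{thm:main}.\qed

\section{Proofs of Theorems~\ref{thm:l1} and~\ref{thm:cut}: Taking square roots}\label{sec:l1}

\paragraph{Proof of Theorem~\ref{thm:l1}.}
We may assume that $n$ is large in terms of $\alpha$. The square root of an $\ell_1$ metric is Euclidean, so $(X,\sqrt\rho)$ is $(\lceil n^\alpha\rceil,n^{-\alpha})$-locally Euclidean. By Theorem~\ref{thm:main} there is a map $f:X\to\ell_2$ with
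\[
\sqrt{\rho(x,y)}\le\|f(x)-f(y)\|\le D\sqrt{\rho(x,y)},\qquad D:=C/\sqrt\alpha.
\]
If $\rho(x,y)\le\rho(x,z)/(4D^2)$, then
\[
\|f(x)-f(y)\|\le\tfrac12\sqrt{\rho(x,z)}\le\tfrac12\|f(x)-f(z)\|.
\]
So Theorem~\ref{thm:CNR} applies with $s=1/(4D^2)$, which depends only on $\alpha$.\qed

\paragraph{Proof of Theorem~\ref{thm:cut}.}
Let $\rho$ be feasible for $\LP_k$. Adding a positive constant to all distances between distinct points preserves feasibility. By continuity we may therefore assume that $\rho$ is a metric. Its $k$-point subsets embed isometrically into $\ell_1$.

For the first item, Theorem~\ref{thm:l1} gives an $\ell_1$ metric $\rho'$ with $\rho\le\rho'\le C_\alpha\sqrt{\log n}\,\rho$. As $\rho'$ is a non-negative combination of cut semimetrics, its ratio \eqref{eq:ratio} is at least $\OPT$. Hence the ratio of $\rho$ is at least $\OPT/(C_\alpha\sqrt{\log n})$.

For the second item, apply Theorem~\ref{thm:main} to $\sqrt\rho$. We get a map $f$ with $\rho(i,j)/D^2\le\|f(i)-f(j)\|^2\le\rho(i,j)$, where $D^2=C^2\log n/\log k$. Using the definition of $\lambda$ in each coordinate of $f$, we obtain
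\[
\sum_{i<j}g_{ij}\,\rho(i,j)\ge\sum_{i<j}g_{ij}\|f(i)-f(j)\|^2\ge\lambda\sum_{i<j}h_{ij}\|f(i)-f(j)\|^2\ge\frac{\lambda}{D^2}\sum_{i<j}h_{ij}\,\rho(i,j).
\]
Thus $\LP_k\ge\lambda/D^2$.\qed

\end{document}
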